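\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PM}{\mathcal{P}_M}
\newcommand{\Pb}{\mathbb{P}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{propo}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\title{Uniqueness and global regularity for the 1D Vlasov equation with logarithmic or Riesz interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Vlasov equation on the line with interaction force $\pm\sgn(x)|x|^{-\alpha}$, $0<\alpha\le1$, has exactly one global weak solution for each bounded initial datum with finite second moments. Smooth compactly supported data of any size give global smooth solutions. All these forces are more singular than the Coulomb force. The endpoint $\alpha=1$ is the logarithmic (Manev) interaction, for which bounded data are critical. The proof combines a time-averaged version of Loeper's functional with a maximal function taken along trajectories.
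\end{abstract}

\tableofcontents

\section{Introduction}

Vlasov equations govern clouds of particles that interact through a mean force. For the Coulomb interaction, a bounded density creates a log-Lipschitz field. Much of the Cauchy theory rests on this fact, including global classical solutions in dimension three \cite{Pfa,LP} and the uniqueness theorem of Loeper \cite{Loe}. We refer to \cite{Hau} for dimension one, and to \cite{Mio,Ngu,Iac} for further results on uniqueness and its failure.

Stronger singularities lead to the Vlasov--Riesz systems. Their model case is the Manev potential $(-\Delta)^{-1/2}\rho$, studied in \cite{BDIV,IVDB}. On the line this is the logarithmic interaction, and the field is the Hilbert transform of the density. The equation is then the mean-field model of a Newtonian log gas. A kernel with the same singularity governs thin layers of vorticity in a shear flow \cite{BCY}.

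For these systems the large data theory of well-posedness is local in time and concerns smooth data: see \cite{IVDB} for the Manev case and \cite{CJ,Cha} for more singular kernels. Some attractive interactions produce blow-up in higher dimensions \cite{BDIV,CJ}. As far as we know, two basic questions are open even on the line, for every Riesz force more singular than the Coulomb one. Are bounded weak solutions unique? Do large smooth data remain smooth? The obstacle is the same for both: with a force $|x|^{-\alpha}$, a bounded density only gives a field in $C^{1-\alpha}$, or in BMO when $\alpha=1$.

We answer both questions positively on the line, for both signs, up to and including the Manev case. As in the uniqueness proof of Han-Kwan, Miot, Moussa and Moyano for the 2D Vlasov--Navier--Stokes system \cite{HMMM}, we compare two solutions through Loeper's functional. Their coupling term calls for a Lipschitz bound that is not available. They replace this bound by a maximal function, and pay for it with the space-time $L^2$ estimate given by viscosity. Our estimates bear some resemblance to theirs, in an equation without dissipation. Our maximal function is taken in time, along trajectories, and the space-time $L^2$ estimate comes from the crossing of particles with different velocities.

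\section{Notations}

We write $\|\cdot\|_p$ for Lebesgue norms and $\widehat u(k)=\int e^{-ikx}u\dd x$. For $f=f(x,v)$ we set
\[
\rho_f:=\int_\R f\dd v,\qquad M_2f:=\iint_{\R^2}v^2f\dd x\dd v .
\]
The set of probability densities on $\R^2$ that are bounded by $M$ and have a finite second moment is denoted by $\PM$, and $W_2$ is the quadratic Wasserstein distance. Unless otherwise stated, constants $C,c$ and those hidden in $\lesssim$ and $O(\cdot)$ depend only on the interaction kernel and on $M$.

Let $J$ be a compact interval, $H$ a real Hilbert space and $u:J\to H$. We denote by $u_J$ the mean of $u$ and put
\[
\osc_Ju:=\Big(\frac1{|J|}\int_J\|u-u_J\|^2\dd t\Big)^{1/2}.
\]
A \emph{unit test function} on $J$ is a function $\phi\in H^1_0(J;H)$ with $|J|^{1/2}\|\dot\phi\|_{L^2(J)}\le1$. It satisfies $\|\phi(t)-\phi(s)\|\le(|t-s|/|J|)^{1/2}$. Since derivatives of elements of $H_0^1$ are exactly the $L^2$ functions with zero mean, for $u\in H^1(J;H)$ we have
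\begin{equation}\label{eq:dual}
\osc_Ju=\sup\Big\{\int_J\langle\dot u,\phi\rangle\dd t\ :\ \phi\text{ unit test function on }J\Big\}.
\end{equation}

Finally, for $\ell>0$ we set
\[
G_\ell(x):=\frac{x}{x^2+\ell^2}=\operatorname{Re}\frac1{x+i\ell},\qquad \lambda(\ell):=\log\Big(1+\frac1\ell\Big),
\]
and $G_0:=\mathrm{p.v.}\,1/x$. We shall use that
\begin{equation}\label{eq:G}
|G_\ell^{(m)}(x)|\le m!\,(x^2+\ell^2)^{-\frac{m+1}2},\qquad \widehat{G_\ell}(k)=-i\pi\sgn(k)e^{-\ell|k|}.
\end{equation}

\section{The Vlasov--Riesz system and main results}

We consider, for $t\ge0$ and $(x,v)\in\R^2$, the system
\begin{equation}\label{eq:VR}
\partial_tf+v\,\partial_xf+E\,\partial_vf=0,\qquad E=K*\rho_f,\qquad f|_{t=0}=f_0 .
\end{equation}
The kernel is given by a signed measure $\mu$ on $[0,\infty)$:
\begin{equation}\label{eq:K}
K=\int G_\ell\dd\mu(\ell),\qquad\int\frac{\dd|\mu|(\ell)}{1+\ell}<\infty .
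\end{equation}
The choice $\mu=\pm\delta_0$ gives $K=\pm\,\mathrm{p.v.}\,1/x$. For $0<\alpha<1$, the choice $\dd\mu=\pm c_\alpha\ell^{-\alpha}\dd\ell$ with a suitable $c_\alpha>0$ gives $K=\pm\sgn(x)|x|^{-\alpha}$.

\subsection{Comments on the existence of solutions}

For $\eps\ge0$ let $K_\eps:=\int G_{\ell+\eps}\dd\mu(\ell)$, so that $K_0=K$. We write $K_\eps=K^\flat_\eps+K^\sharp_\eps$, where the two terms correspond to $\ell\le1$ and to $\ell>1$. Convolution with $G_\ell$ is a multiple of the Hilbert transform composed with the Poisson semigroup. Hence convolution with $K_\eps^\flat$ is bounded on $L^3$ and on each $H^s$, uniformly in $\eps$. The function $K^\sharp_\eps$ and each of its derivatives are bounded and Lipschitz in $\eps$, uniformly in $(x,\eps)$.

For $f\in\PM$, optimizing $\rho_f\le2RM+R^{-2}\int v^2f\dd v$ in $R$ gives $\|\rho_f\|_3^3\lesssim M_2f$. By H\"older's inequality,
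\begin{equation}\label{eq:rhoE}
\int_\R\rho_f\,|K_\eps*\rho_f|^2\dd x\lesssim1+M_2f,\qquad\eps\ge0 .
\end{equation}
The following definition therefore makes sense.

\begin{defi}\label{def:sol}
A datum $f_0$ is \emph{admissible} if $f_0\in\PM$ for some $M$. A \emph{weak solution} with datum $f_0$ is a nonnegative $f\in L^\infty_{\rm loc}(\R_+;L^1\cap L^\infty(\R^2))$ such that $M_2f\in L^\infty_{\rm loc}(\R_+)$ and, for all $\varphi\in C_c^\infty([0,\infty)\times\R^2)$,
\[
\int_0^\infty\!\!\iint f\,(\partial_t\varphi+v\,\partial_x\varphi+E\,\partial_v\varphi)=-\iint f_0\,\varphi(0),\qquad E=K*\rho_f .
\]
\end{defi}

The normalization of the mass is harmless, since multiplying $f$ by a constant amounts to changing $\mu$. Global weak solutions can be built by the compactness method of \cite{DL}. In Appendix \ref{app:ex} we construct one that satisfies
\begin{equation}\label{eq:bounds}
f(t)\in\PM,\qquad1+M_2f(t)\le e^{Ct}(1+M_2f_0).
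\end{equation}

\subsection{Main results: uniqueness, stability and regularity}

\begin{thm}\label{thm:uni}
Let $K$ satisfy \eqref{eq:K}. For each admissible datum, \eqref{eq:VR} has exactly one weak solution. Moreover, let $f,g$ be the solutions with data $f_0,g_0\in\PM$.
\begin{itemize}
\item[(i)] For each $T>0$ there is $\gamma=\gamma(\mu,M,T)>0$ such that, if $W_2(f_0,g_0)\le1$,
\[
\sup_{t\le T}W_2(f(t),g(t))\le C'\,W_2(f_0,g_0)^\gamma .
\]
Here $C'$ depends only on $\mu$, $M$, $T$ and a bound for $M_2f_0+M_2g_0$.
\item[(ii)] If $\int_{[0,1]}|\log\ell|^2\dd|\mu|<\infty$, in particular if $K=\pm\sgn(x)|x|^{-\alpha}$ with $0<\alpha<1$, then
\[
W_2(f(t),g(t))\le Ce^{Ct}\,W_2(f_0,g_0)\qquad\text{for all }t\ge0 .
\]
\end{itemize}
\end{thm}

\begin{thm}\label{thm:reg}
If in addition $f_0\in C_c^\infty(\R^2)$, the solution belongs to $C^\infty([0,\infty)\times\R^2)$ and its support is bounded on bounded time intervals.
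\end{thm}

\begin{rem}
Definition \ref{def:sol} assumes no energy inequality, no renormalization property and no flow.
\end{rem}

\begin{rem}
When $K=\pm\,\mathrm{p.v.}\,1/x$, the equation is invariant under $f\mapsto f(t,cx,cv)$. This is also the scaling of 2D Euler vorticities, and Theorem \ref{thm:uni} is the counterpart of Yudovich's theorem \cite{Yud}.
\end{rem}

\subsection{Strategy and outline}

\subsubsection{Strategy of the proof}

We compare an arbitrary weak solution with the solution of the system with kernel $K_\eps$. There are four steps.
\begin{enumerate}
\item We estimate the total effect of all particles on a given trajectory, assuming that a maximal function of $\partial_xE$ is small.
\item This estimate controls the same maximal function, so the assumption holds on time intervals of length about $1/|\log\eps|$.
\item Loeper's functional then shows that the regularized dynamics is Lipschitz for $W_2$, with constant $\eps^{-Ct}$ up to logarithms.
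\item Every weak solution solves the regularized system with an error $O(\eps^{1/12})$. For short times this beats $\eps^{-Ct}$.
\end{enumerate}

Several ingredients have a history. Gaining regularity by integrating the field along trajectories goes back at least to \cite{Pfa}, and is central in \cite{ChJ,HJ}. Related smoothing estimates for Sobolev solutions appear in \cite{HR,Cha}. Maximal functions were used to control flows in \cite{CDL}. Step 4 uses the error formula for Lipschitz semigroups \cite{Bre}, and Yudovich's way of playing a large parameter against a short time. The main new point is the estimate of Step 1, which loses only one logarithm.

\subsubsection{Outline of the paper}

Section \ref{sec:tools} presents the tools and Section \ref{sec:apriori} the preliminary estimates. The four steps are carried out in Section \ref{sec:steps}. Section \ref{sec:comments} discusses the limits of the method. Existence is proved in Appendix \ref{app:ex}, and Theorem \ref{thm:reg} in Appendix \ref{app:reg}.

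\section{Proof of Theorem \ref{thm:uni}}

\subsection{Some of the main tools}\label{sec:tools}

\subsubsection{A maximal function in time}

For a continuous real function $q$ on a compact interval $I$, with primitive $q^{(-1)}$, we define
\[
[q]_I:=\sup_{J\subset I}\osc_Jq^{(-1)} .
\]
This is the supremum of the (quadratic) sharp maximal function of $q^{(-1)}$. By \eqref{eq:dual}, it is the best constant in
\begin{equation}\label{eq:max}
\Big|\int_Jq\,\phi\dd t\Big|\le[q]_I\,|J|^{1/2}\|\dot\phi\|_2,\qquad J\subset I,\quad\phi\in H^1_0(J).
\end{equation}
After rescaling $J$ to $[0,1]$, we see that moving each endpoint of $J$ by at most $\delta$ changes $\osc_Jq^{(-1)}$ by at most $\delta\|q\|_\infty$. So $t\mapsto[q]_{[t_0,t]}$ is Lipschitz with constant $\|q\|_\infty$.

We call a field $E(t,x)$ \emph{regular} if $E$ and $\partial_xE$ are bounded and continuous. Its \emph{trajectories} are the solutions of $\ddot X=E(t,X)$. Its flow $\Phi_{t,s}$ on $\R^2$ is $C^1$ and preserves Lebesgue measure. Our substitute for the Lipschitz norm of $E$ is
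\[
B(I):=\sup\big\{[\partial_xE(\cdot,X(\cdot))]_I\ :\ X\text{ trajectory of }E\big\}.
\]
By the previous observation, $t\mapsto B([t_0,t])$ is continuous. We say that $I$ is \emph{short} if
\[
|I|\le1\qquad\text{and}\qquad|I|\,B(I)\le\tfrac1{16}.
\]

\subsubsection{Loeper's functional, averaged in time}

If $\xi(t)\in H=L^2(f_0)$ is the difference between the positions given by two flows, Loeper's functional is $\|\xi(t)\|^2+\|\dot\xi(t)\|^2$. Here velocities oscillate too much for a pointwise Gronwall argument. We work instead with
\[
Q_J(\xi):=\sup_J\|\xi\|+|J|^{1/2}\|\dot\xi\|_{L^2(J;H)},
\]
which is nondecreasing in $J$. The next lemma replaces Gronwall's.

\begin{lem}\label{lem:growth}
Let $1\le N\le N_*$, and let $n:(0,1]\to[0,N]$ be nondecreasing with $\sum_{k\ge0}n(2^{-k})\le N_*$. Assume that $\xi\in C^1([0,T];H)$ satisfies
\[
\osc_J\dot\xi\le n(|J|)\,Q_J(\xi)\qquad\text{for all }J\subset[0,T]\text{ with }|J|\le1/N .
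\]
Then, with a universal constant $C$,
\[
\|\xi(t)\|+\|\dot\xi(t)\|\le CN_*^5e^{CNt}\big(\|\xi(0)\|+\|\dot\xi(0)\|\big),\qquad t\in[0,T].
\]
\end{lem}

\begin{proof}
Let $|J|\le1/(12N)$ and let $J^-$ be the left half of $J$. Put $D:=|J|^{1/2}\|\dot\xi\|_{L^2(J)}$ and $D':=|J|\osc_J\dot\xi$, so that $D'\le Q_J/12$. Comparing the constant $(\dot\xi)_J$ with $\dot\xi$ on $J^-$ gives $|J|\,\|(\dot\xi)_J\|\le2Q_{J^-}+2D'$. Hence $D\le2Q_{J^-}+3D'$ and $Q_J\le Q_{J^-}+2D\le5Q_{J^-}+6D'$. Therefore
\begin{equation}\label{eq:double}
Q_J\le10\,Q_{J^-}.
\end{equation}
Next, for $s\in J$, halve $J$ repeatedly so as to obtain intervals $J_k\ni s$ of length $2^{-k}|J|$. The means of $\dot\xi$ on $J_k$ and $J_{k+1}$ differ by at most $\sqrt2\,n(2^{-k})Q_J$. Summing,
\begin{equation}\label{eq:point}
\|\dot\xi(s)-(\dot\xi)_J\|\le\sqrt2\,N_*Q_J .
\end{equation}

Let $a:=\|\xi(0)\|+\|\dot\xi(0)\|$ and $J=[0,h]$ with $h\le1/(12N_*)$. By \eqref{eq:point}, $\sup_J\|\dot\xi-\dot\xi(0)\|\le3N_*Q_J$. Thus $Q_J\le a+6hN_*Q_J$, which gives $Q_J\le2a$. This proves the lemma for $t\le1/(12N_*)$.

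For larger $t$, let $h_0$ and $h_1$ be the largest numbers of the form $2^{-k}t$, $k\ge0$, that do not exceed $1/(12N_*)$ and $1/(12N)$ respectively. Then $h_0>1/(24N_*)$ and $h_1/h_0\le2N_*$. Repeated use of \eqref{eq:double} yields $Q_{[0,h_1]}\le CN_*^4a$. Again by \eqref{eq:double}, shifting a window of length $h_1$ to the right by $h_1/2$ multiplies $Q$ by at most $10$. After at most $48Nt$ shifts we reach $J=[t-h_1,t]$. There, \eqref{eq:point} gives $\|\dot\xi(t)\|\le(h_1^{-1}+\sqrt2N_*)Q_J\le26N_*Q_J$.
\end{proof}

\subsubsection{Two results from optimal transport}

The first is due to Brenier \cite{Bren} and McCann \cite{McC}, and is also a key point in \cite{Loe}. The second is Ambrosio's superposition principle \cite[Lemma 8.1.2 and Theorem 8.2.1]{AGS}.

\begin{propo}\label{prop:OT}
\emph{(a)} Let $f_0,g_0\in\PM$. There is a map $\mathcal T$ pushing $f_0$ to $g_0$ with $\|\mathcal T-\mathrm{Id}\|_{L^2(f_0)}=W_2(f_0,g_0)$. For all $\theta\in[0,1]$, the image of $f_0$ under $(1-\theta)\mathrm{Id}+\theta\mathcal T$ belongs to $\PM$.

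\emph{(b)} Let $f(t)$ be probability measures solving $\partial_tf+\operatorname{div}(bf)=0$ on $(0,T)$, where $b$ is Borel and $\int_0^T\!\int|b|^2\dd f\dd t<\infty$. Then $f$ has a narrowly continuous representative. Moreover there is a probability measure on the absolutely continuous integral curves of $b$ whose marginal at each time $t$ is $f(t)$.
\end{propo}

A weak solution conserves mass, and by \eqref{eq:rhoE} part (b) applies to it with $b=(v,E)$. We always use the continuous representative. Then $f(t)\in\PM$ for all $t\in[0,T]$, where $M=\|f\|_{L^\infty((0,T)\times\R^2)}$.

\subsection{Some \emph{a priori} estimates}\label{sec:apriori}

\subsubsection{Velocity averaging}

We need a form of the averaging lemma of \cite{DL} without a cut-off in velocity. The proof follows \cite{BD}.

\begin{lem}\label{lem:av}
Let $g,g_1\in L^\infty(0,T;L^1\cap L^2(\R^2))$ satisfy $\partial_tg+v\,\partial_xg=\partial_vg_1$. Then
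\[
\|\rho_g\|_{L^2(0,T;H^{1/4})}\le C_T\big(\|\rho_g\|_2+\|g\|_2+\|g_1\|_2\big),
\]
where the norms on the right are taken in all variables.
\end{lem}

\begin{proof}
Only frequencies $|k|\ge4/T^2$ need attention. Take Fourier transforms in $(x,v)$. Testing the equation with $e^{-ik(x-sv)}$, cut off by a function of $(x-sv,v)$, gives
\[
\widehat{\rho_g}(t,k)=\widehat g(t+s,k,-ks)+ik\int_0^su\,\widehat{g_1}(t+u,k,-ku)\dd u .
\]
Let $\delta=|k|^{-1/2}\le T/2$. Average over $s\in(0,\delta)$ if $t\le T/2$, and over $s\in(-\delta,0)$ otherwise. By the Cauchy--Schwarz inequality and the change of variables $(t,s)\mapsto(t+s,-ks)$,
\[
\int_0^T|\widehat{\rho_g}(t,k)|^2\dd t\le\frac C{\delta|k|}\|\widehat g(\cdot,k,\cdot)\|_2^2+C|k|\delta^3\|\widehat{g_1}(\cdot,k,\cdot)\|_2^2 .
\]
Both coefficients equal $C|k|^{-1/2}$, and Plancherel's theorem concludes.
\end{proof}

\begin{lem}\label{lem:cons}
Let $0\le\eps'\le\eps\le1$. Let $f$ be a weak solution on $[0,T]$ for the kernel $K_{\eps'}$, with $f(t)\in\PM$ and $M_2f(t)\le A$. Then $\|\rho_f\|_{L^2(0,T;H^{1/4})}\le C'$, and $e:=(K_{\eps'}-K_\eps)*\rho_f$ satisfies
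\[
\|e\|_{L^2(0,T;L^3+L^\infty)}+\int_0^T\|e(t)\|_{L^2(\rho_f(t))}\dd t\le C'\eps^{1/12},
\]
where $C'$ depends only on $\mu,M,A,T$.
\end{lem}

\begin{proof}
By \eqref{eq:rhoE}, Lemma \ref{lem:av} applies with $g=f$ and $g_1=-Ef$. The part of $e$ coming from $K^\sharp$ is $O(\eps)$ in $L^\infty$. The other part is obtained from $\rho_f$ by a Fourier multiplier of size $O(\min(1,\eps|k|))$. Its $H^{1/6}$ norm is thus $O(\eps^{1/12}\|\rho_f\|_{H^{1/4}})$. It remains to use the embedding $H^{1/6}(\R)\subset L^3(\R)$ and the bound on $\|\rho_f\|_3$.
\end{proof}

\subsubsection{The regularized system}

For $\eps>0$ the kernel $K_\eps$ is smooth and bounded, with bounded derivatives. On any probability space $(\Omega,\Pb)$, the equation
\begin{equation}\label{eq:lag}
\ddot X=\mathcal F(X),\qquad\mathcal F(X)(\omega):=\int_\Omega K_\eps\big(X(\omega)-X(\omega')\big)\dd\Pb(\omega'),
\end{equation}
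is a globally Lipschitz ODE in $L^2(\Pb)$. By Dobrushin's theory \cite{Dob}, if $(X,\dot X)(0)$ has law $f_0$, then the law of $(X,\dot X)(t)$ is the unique solution of \eqref{eq:VR} with kernel $K_\eps$. We denote it by $S^\eps_tf_0$, $t\in\R$. The field of this solution is regular, and the group $S^\eps_t$ preserves $\PM$.

The estimates will be expressed through
\begin{gather*}
N_\eps:=1+\int\lambda(\ell+\eps)\dd|\mu|,\qquad N^*_\eps:=N_\eps+\int\lambda(\ell+\eps)^2\dd|\mu|,\\
n_\eps(h):=h+\int\min\big\{\lambda(\ell+\eps),\,h(\ell+\eps)^{-2}\big\}\dd|\mu| .
\end{gather*}
We have $n_\eps(1)\le N_\eps$. Since $\sum_{k\ge0}\min\{\lambda(\ell),2^{-k}\ell^{-2}\}\lesssim\lambda(\ell)+\lambda(\ell)^2$, we also have $\sum_kn_\eps(2^{-k})\lesssim N^*_\eps$. Both $N_\eps$ and $N_\eps^*$ are nonincreasing in $\eps$, and
\begin{equation}\label{eq:N}
N_\eps\lesssim|\log\eps|,\qquad N^*_\eps\lesssim|\log\eps|^2\qquad\text{for }\eps\le1/2 .
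\end{equation}
They remain bounded as $\eps\to0$ under the assumption of Theorem \ref{thm:uni}(ii).

\subsubsection{Trajectories on a short interval}

\begin{lem}\label{lem:jac}
Let $[q]_I\le B$ with $B|I|\le1/16$, and let $s\in I$. Let $j=j(\cdot,s)$ solve $\ddot j=qj$, $j(s)=0$, $\dot j(s)=1$. Then for $t\in I$, with $\tau=t-s$,
\begin{gather}
|j(t)-\tau|\le8B\tau^2\le|\tau|/2,\label{eq:j1}\\
\Big|j(t)-\tau-\int_s^t(t-u)(u-s)q(u)\dd u\Big|\le16B^2|\tau|^3.\label{eq:j2}
\end{gather}
\end{lem}

\begin{proof}
By translation and reflection we may take $s=0<t$. Norms are in $L^2(0,t)$. If $\psi\in H^1(0,t)$ and $\psi(0)=0$, then \eqref{eq:max} with $\phi(u)=(t-u)\psi(u)$ gives
\begin{equation}\label{eq:volt}
\Big|\int_0^t(t-u)q(u)\psi(u)\dd u\Big|\le2Bt^{3/2}\|\dot\psi\|.
\end{equation}
Since $j(t)=t+\int_0^t(t-u)qj\dd u$, we get $\|j(t)/t-1\|\le2Bt\|\dot j\|$. For $\phi\in H^1_0(0,t)$ we have $\|(j\phi)'\|\le2t^{1/2}\|\dot j\|\,\|\dot\phi\|$. So \eqref{eq:dual} and \eqref{eq:max} give $\|\dot j-j(t)/t\|\le2Bt\|\dot j\|$. Altogether $\|\dot j-1\|\le4Bt\|\dot j\|$, whence $\|\dot j-1\|\le8Bt^{3/2}$. This implies \eqref{eq:j1}. Then \eqref{eq:j2} is \eqref{eq:volt} for $\psi(u)=j(u)-u$.
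\end{proof}

Let now $E$ be regular and let $J=[t_0,t_1]$, of length $h$, lie in a short interval. The derivative of $X(t)$ with respect to $\dot X(s)$, at fixed $X(s)$, is the function $j(t,s)$ associated with $q=\partial_xE(\cdot,X)$. By \eqref{eq:j1}, $\dot X(s)\mapsto X(t)$ is a diffeomorphism of $\R$ for $t\ne s$. In particular two distinct trajectories meet at most once in $J$.

We label trajectories by their phase $b\in\R^2$ at time $t_0$, and fix one of them, $X_a$. Put
\[
R:=X_b-X_a,\qquad y:=R(t_0),\qquad z:=R(t_1),\qquad r:=|y|+|z| .
\]
Then $b\mapsto(y,z)$ is a diffeomorphism of $\R^2$, with Jacobian $j(t_1,t_0)$. Therefore
\begin{equation}\label{eq:yz}
\frac2{3h}\dd y\dd z\le\dd b\le\frac2h\dd y\dd z .
\end{equation}

\emph{Trajectories that do not cross $X_a$.} In the coordinates $(y,z)$ we have $\partial_zX_b(t)=j(t,t_0)/j(t_1,t_0)$ and $\partial_yX_b(t)=j(t,t_1)/j(t_0,t_1)$. Integrating along the segment from $(0,0)$ to $(y,z)$, we obtain
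\begin{equation}\label{eq:nocross}
|R(t)|\ge\tfrac13\big((1-\beta)|y|+\beta|z|\big)\quad\text{if }yz\ge0,\qquad\beta:=\frac{t-t_0}h .
\end{equation}

\emph{Trajectories that cross $X_a$.} If $yz<0$, then $R$ vanishes at exactly one time $s\in(t_0,t_1)$, and $w:=\dot R(s)\ne0$. Let $q_\nu$ and $j_\nu$ be associated with the trajectory whose phase at time $s$ is $(X_a(s),\dot X_a(s)+\nu)$. Then
\begin{equation}\label{eq:fan}
R(t)=\int_0^wj_\nu(t,s)\dd\nu,\qquad\text{and in particular}\qquad r\le\tfrac32|w|h .
\end{equation}
The map $(s,w)\mapsto b=\Phi_{t_0,s}(X_a(s),\dot X_a(s)+w)$ is injective on $\{w\neq0\}$. Its two partial derivatives are the images of $(-w,0)$ and $(0,1)$ under $\nabla\Phi_{t_0,s}$. Hence
\begin{equation}\label{eq:flux}
\dd b=|w|\dd s\dd w .
\end{equation}

\subsection{The proof in four steps}\label{sec:steps}

\subsubsection{Step 1: the interaction estimate}

We keep the notation just introduced. We first show that a crossing can be replaced by a crossing at constant speed, with an error that is uniform in $\ell$.

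\begin{lem}\label{lem:cross}
Let $J$ lie in a short interval $I$, let $B=B(I)$, and assume $yz<0$. For all $\ell>0$ and all unit test functions $\phi$ on $J$,
\[
\Big|\int_J\big[G_\ell'(R(t))-G_\ell'(w(t-s))\big]\phi(t)\dd t\Big|\lesssim\frac B{w^2}.
\]
\end{lem}

\begin{proof}
Translate time so that $s=0$. Put $\sigma=\ell/|w|$ and $G=G_\sigma$, so that $G'_\ell(wx)=w^{-2}G'(x)$. By \eqref{eq:fan} and Lemma \ref{lem:jac},
\[
R(t)=w\big(t+p(t)+O(B^2|t|^3)\big),\qquad p(t):=\int_0^t(t-u)\,u\,\bar q(u)\dd u,
\]
where $\bar q:=w^{-1}\int_0^wq_\nu\dd\nu$ satisfies $[\bar q]_I\le B$. The same lemma gives $|R/w-t|\le8Bt^2\le|t|/2$ and $|p|\lesssim Bt^2$. Taylor's formula and \eqref{eq:G} yield
\[
G'(R/w)-G'(t)=G''(t)p(t)+O(B^2),\qquad|G''(t)p(t)|\lesssim B/|t| .
\]
Since $B^2h\le B$, it remains to prove that $|\int_JG''p\,\phi\dd t|\lesssim B$.

We have $|\phi(t)-\phi(0)|\le(|t|/h)^{1/2}$, so replacing $\phi$ by $\phi(0)$ costs $O(B)$. Let $\tau$ be the distance from $0$ to $\partial J$. Then $|\phi(0)|\le(\tau/h)^{1/2}$, and the region $|t|>\tau$ contributes $O(B(\tau/h)^{1/2}\log(h/\tau))=O(B)$. In the remaining region we use Fubini's theorem and the oddness of $G''$:
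\[
\int_{-\tau}^\tau G''p\dd t=\int_{-\tau}^\tau\bar q\,\Theta\dd u,\qquad\Theta(u):=|u|\int_{|u|}^\tau G''(t)(t-|u|)\dd t .
\]
Integrating by parts,
\begin{equation}\label{eq:Theta}
\Theta(u)=\frac{u^2}{u^2+\sigma^2}+|u|\big(G'(\tau)(\tau-|u|)-G(\tau)\big).
\end{equation}
Thus $\Theta$ is even, Lipschitz, vanishes at $\pm\tau$, and satisfies
\[
|u\,\Theta'(u)|\le2\min\Big(\frac{u^2}{\sigma^2},\frac{\sigma^2}{u^2}\Big)+\frac{2|u|}\tau .
\]
Let $\tau_k=2^{-k}\tau$ for $k\ge0$. Let $\Theta_k$ be the primitive of $\Theta'\mathbf 1_{\{\tau_{k+1}<|u|\le\tau_k\}}$ that vanishes at $-\tau$. Since $\Theta'$ is odd, $\Theta_k\in H^1_0(-\tau_k,\tau_k)$, and $\Theta=\sum_k\Theta_k$ uniformly. Applying \eqref{eq:max} to each term,
\[
\Big|\int_{-\tau}^\tau\bar q\,\Theta\dd u\Big|\lesssim B\sum_{k\ge0}\Big[\min\Big(\frac{\tau_k^2}{\sigma^2},\frac{\sigma^2}{\tau_k^2}\Big)+2^{-k}\Big]\lesssim B.\qedhere
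\]
\end{proof}

\begin{propo}\label{prop:key}
Let $E$ be regular and let $J=[t_0,t_1]$ lie in a short interval. Let $f\in\PM$ be a density on the labels $b$. For all $\ell>0$, all trajectories $X_a$ and all unit test functions $\phi$ on $J$,
\[
\int_{\R^2}f(b)\,\Big|\int_JG_\ell'\big(X_a(t)-X_b(t)\big)\phi(t)\dd t\Big|\dd b\lesssim\min\{\lambda(\ell),|J|\ell^{-2}\}.
\]
\end{propo}

\begin{proof}
Denote the inner integral by $\mathcal I(b)$, and note that $G'_\ell$ is even. We always have $|\mathcal I|\le h\ell^{-2}$. This gives the second bound, and also the first one when $\ell\ge1$. Assume $\ell<1$. We split the labels into three sets.

\emph{Close labels: $r\le\ell$.} By \eqref{eq:yz} they have measure at most $4\ell^2/h$, so they contribute at most $4M$.

\emph{Labels with $r>\ell$ and $yz\ge0$.} Suppose that $|y|\le|z|$, the other case being symmetric. We have $|\phi|\le\beta^{1/2}$ and $|G'_\ell(R)|\le R^{-2}$. So \eqref{eq:nocross} gives
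\[
|\mathcal I(b)|\lesssim h\int_0^1\frac{\beta^{1/2}\dd\beta}{\max(|y|,\beta|z|)^2}\lesssim\frac h{r\,|yz|^{1/2}} .
\]
By \eqref{eq:yz}, the contribution is $O\big(\int f\,r^{-1}|yz|^{-1/2}\dd y\dd z\big)$. The part $\ell<r\le1$ is $O(M|\log\ell|)$. On $\{r>1\}$ the weight $r^{-1}|yz|^{-1/2}$ belongs to $L^{3/2}$, while $\int f^3\dd y\dd z\le\frac32M^2$. That part is therefore $O(1)$.

\emph{Labels with $r>\ell$ and $yz<0$.} Here $|w|\ge2\ell/(3h)$ by \eqref{eq:fan}. Extend $\phi$ by zero and set $\mathcal H(s,w):=w^2\mathcal I(b)$. By Lemma \ref{lem:cross},
\[
\mathcal H(s,w)=(G_{\ell/|w|}*\dot\phi)(s)+O(B).
\]
Since $|\widehat{G_\sigma}|\le\pi$ and $Bh\le1$, we obtain $\|\mathcal H(\cdot,w)\|_{L^2(J)}\lesssim h^{-1/2}$ for each $w$. By \eqref{eq:flux}, we have to bound $\iint f\,|\mathcal H|\,|w|^{-1}\dd s\dd w$. The range $|w|\le1/h$ contributes
\[
O\Big(M\int_{2\ell/(3h)}^{1/h}\frac{\dd w}w\Big)=O(\lambda(\ell)).
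\]
By the Cauchy--Schwarz inequality and \eqref{eq:flux}, the range $|w|>1/h$ contributes at most
\[
\|f\|_2\Big(\int_{|w|>1/h}\|\mathcal H(\cdot,w)\|_{L^2(J)}^2\frac{\dd w}{|w|^3}\Big)^{1/2}\lesssim h^{1/2}\le1.\qedhere
\]
\end{proof}

\subsubsection{Step 2: control of the maximal function}

We allow for an additional Lipschitz force, which will be needed in Appendix \ref{app:reg}. Define
\[
L_\eps(t):=C_*(N^*_\eps)^5e^{C_*N_\eps t},
\]
where $C_*=C_*(\mu,M)$ is large enough for Propositions \ref{prop:flow} and \ref{prop:lip} below.

\begin{propo}\label{prop:flow}
Let $\eps>0$. Let $f(t)\in\PM$ be transported by the flow of a regular field $E$ such that $|\partial_x(E-K_\eps*\rho_f)|\le1$. There is $c>0$ such that every interval $I$ with $|I|\le c/N_\eps$ is short and satisfies $B(I)\lesssim n_\eps(|I|)$. Moreover $\|\nabla\Phi_{t,s}\|_\infty\le L_\eps(|t-s|)$.
\end{propo}

\begin{proof}
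Let $I$ be short and $J=[t_0,t_1]\subset I$. Up to a term bounded by $1$,
\[
\partial_xE(t,X_a(t))=\iint G'_{\ell+\eps}\big(X_a(t)-X_b(t)\big)f(t_0,b)\dd b\dd\mu(\ell).
\]
Proposition \ref{prop:key} thus gives $B(I)\le C_1n_\eps(|I|)\le C_1N_\eps$. Set $c=\min(1,1/(32C_1))$. The continuous function $t\mapsto(t-s)B([s,t])$ vanishes at $t=s$. For $t-s\le c/N_\eps$, it is at most $1/32$ whenever it is at most $1/16$. It therefore never reaches $1/16$, which proves the first claim.

The entries of $\nabla\Phi_{t,s}$ are values of $\xi$ and $\dot\xi$, where $\ddot\xi=q\xi$ and $q=\partial_xE(\cdot,X_a)$. For scalar $\xi\in H^1(J)$ and $\phi\in H^1_0(J)$ we have $\|(\xi\phi)'\|_2\le Q_J(\xi)\|\dot\phi\|_2$. So \eqref{eq:max} gives, for $|J|\le c/N_\eps$,
\begin{equation}\label{eq:local}
\Big|\int_Jq\,\xi\,\phi\dd t\Big|\lesssim n_\eps(|J|)\,Q_J(\xi)\,|J|^{1/2}\|\dot\phi\|_2 .
\end{equation}
By \eqref{eq:dual}, Lemma \ref{lem:growth} applies with $N=CN_\eps$ and $N_*=CN^*_\eps$. This settles $t\ge s$. The other case follows because a $2\times2$ matrix of determinant one has the same norm as its inverse.
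\end{proof}

\subsubsection{Step 3: Wasserstein estimate for the regularized system}

\begin{propo}\label{prop:lip}
For $\eps>0$, $t\ge0$ and $f_0,g_0\in\PM$,
\[
W_2(S^\eps_tf_0,S^\eps_tg_0)\le L_\eps(t)\,W_2(f_0,g_0).
\]
\end{propo}

\begin{proof}
Take $\Omega=\R^2$, $\Pb=f_0$ and $H=L^2(\Pb)$. Let $X_\theta$ solve \eqref{eq:lag} with initial phase $(1-\theta)\mathrm{Id}+\theta\mathcal T$, where $\mathcal T$ is given by Proposition \ref{prop:OT}(a). The curve $\theta\mapsto(X_\theta,\dot X_\theta)(t)$ is Lipschitz in $H^2$. It is also differentiable, and $\xi=\partial_\theta X_\theta$ solves
\begin{equation}\label{eq:lin}
\ddot\xi(\omega)=\int_\Omega K_\eps'\big(X_\theta(\omega)-X_\theta(\omega')\big)\big(\xi(\omega)-\xi(\omega')\big)\dd\Pb(\omega'),\quad(\xi,\dot\xi)(0)=\mathcal T-\mathrm{Id}.
\end{equation}
Indeed, the difference quotients solve equations of the same form, whose coefficients are uniformly bounded and converge in measure. The corresponding operators converge strongly on $H$, and Gronwall's lemma gives the convergence of the quotients.

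Fix $\theta$ and write $X=X_\theta$. Its phase has a law in $\PM$, so Propositions \ref{prop:key} and \ref{prop:flow} apply, at positive and negative times. We claim that
\begin{equation}\label{eq:claim}
\osc_J\dot\xi\lesssim n_\eps(|J|)\,Q_J(\xi)\qquad\text{if }|J|\le c/(3N_\eps).
\end{equation}
Let $\zeta$ be an $H$-valued unit test function on $J=[t_0,t_1]$. By \eqref{eq:lin},
\[
\int_J\langle\ddot\xi,\zeta\rangle\dd t=\int_\Omega\int_J\partial_xE(t,X)\,\xi\,\zeta\dd t\dd\Pb-\iint_J\mathcal D^{\ell+\eps}_t(\xi,\zeta)\dd t\dd\mu(\ell),
\]
where
\[
\mathcal D_t^\ell(\xi,\zeta):=\iint_{\Omega\times\Omega}G'_\ell\big(X(t,\omega)-X(t,\omega')\big)\,\xi(\omega')\,\zeta(\omega)\dd\Pb\dd\Pb .
\]

For the first term we use \eqref{eq:local} for each $\omega$. Since
\[
Q_J(\xi(\cdot,\omega))\le|\xi(t_0,\omega)|+2|J|^{1/2}\|\dot\xi(\cdot,\omega)\|_{L^2(J)},
\]
the Cauchy--Schwarz inequality in $\omega$ bounds this term by $Cn_\eps(|J|)Q_J(\xi)$.

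The second term is the one in which a derivative is lost. As $\widehat{G'_\ell}=\pi|k|e^{-\ell|k|}\ge0$, the symmetric form $\mathcal D^\ell_t$ is nonnegative. It is a smoothed $\dot H^{1/2}$ product of densities, and it plays the role that the viscous dissipation has in \cite{HMMM}. Let $g\in H$ be independent of time. Let $\phi$ equal $1$ on $J$, vanish outside the concentric interval $3J$, and be affine on the two remaining pieces. Then $\phi/\sqrt6$ is a unit test function on the short interval $3J$. By positivity, Proposition \ref{prop:key} and Schur's test,
\[
\int_J\mathcal D^\ell_t(g,g)\dd t\le\int_{3J}\phi\,\mathcal D^\ell_t(g,g)\dd t\lesssim m_\ell\|g\|^2,\qquad m_\ell:=\min\{\lambda(\ell),|J|\ell^{-2}\}.
\]
Now write $\xi(t)=\xi(t_0)+\int_J\mathbf 1_{u<t}\,\dot\xi(u)\dd u$. Minkowski's inequality gives
\[
\Big(\int_J\mathcal D^\ell_t(\xi(t),\xi(t))\dd t\Big)^{1/2}\lesssim m_\ell^{1/2}\Big(\|\xi(t_0)\|+\int_J\|\dot\xi\|\dd u\Big)\le m_\ell^{1/2}Q_J(\xi).
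\]
The same bound holds for $\zeta$, and $Q_J(\zeta)\le2$. By the Cauchy--Schwarz inequality, $|\int_J\mathcal D^\ell_t(\xi,\zeta)\dd t|\lesssim m_\ell\,Q_J(\xi)$. Replacing $\ell$ by $\ell+\eps$ and integrating against $|\mu|$ proves \eqref{eq:claim}.

Lemma \ref{lem:growth} now yields $\|(\xi,\dot\xi)(t)\|\le L_\eps(t)W_2(f_0,g_0)$. Integrate over $\theta\in[0,1]$, and observe that the phases of $X_0(t)$ and $X_1(t)$ form a coupling of $S^\eps_tf_0$ and $S^\eps_tg_0$.
\end{proof}

\subsubsection{Step 4: end of the proof}

Let $f$ be any weak solution of \eqref{eq:VR} and let $T>0$. Choose $M$ and $A$ such that $f(t)\in\PM$ and $M_2f(t)\le A$ on $[0,T]$. Below, $C'$ depends only on $\mu,M,A,T$. For $0<\eps\le1/2$, put $e_\eps:=(K-K_\eps)*\rho_f$.

Let $\Pb$ be the measure on integral curves given by Proposition \ref{prop:OT}(b). The position $X$ of these curves satisfies
\[
\ddot X=\mathcal F(X)+e_\eps(t,X)\qquad\text{in }L^2(\Pb).
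\]
Compare $X$ with the solution of \eqref{eq:lag} that has the same phase at time $s$. Gronwall's lemma gives, with a constant $C_\eps$ depending on $\eps$,
\[
W_2\big(f(s+h),S^\eps_hf(s)\big)\le e^{C_\eps h}\int_s^{s+h}\|e_\eps(u)\|_{L^2(\rho_f(u))}\dd u .
\]
Now let $t\le T$, $h=t/m$ and $t_i=ih$. The points $S^\eps_{t-t_i}f(t_i)$, $0\le i\le m$, join $S^\eps_tf_0$ to $f(t)$. By Proposition \ref{prop:lip},
\[
W_2\big(f(t),S^\eps_tf_0\big)\le L_\eps(t)\sum_{i<m}W_2\big(f(t_{i+1}),S^\eps_hf(t_i)\big).
\]
Letting $m\to\infty$ and using Lemma \ref{lem:cons}, we arrive at
\begin{equation}\label{eq:error}
W_2\big(f(t),S^\eps_tf_0\big)\le C'L_\eps(t)\,\eps^{1/12}.
\end{equation}

If $g$ is a second weak solution obeying the same bounds, \eqref{eq:error} and Proposition \ref{prop:lip} give
\begin{equation}\label{eq:final}
W_2(f(t),g(t))\le L_\eps(t)\big(C'\eps^{1/12}+W_2(f_0,g_0)\big).
\end{equation}
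By \eqref{eq:N}, $L_\eps(t)\lesssim|\log\eps|^{10}\eps^{-Ct}$. So there is $T_*=T_*(\mu,M)>0$ such that $L_\eps(t)\lesssim\eps^{-1/24}$ for $t\le T_*$. Put $W=W_2(f_0,g_0)$. Choose $\eps=\min(W^{12},1/2)$ if $W>0$, and let $\eps\to0$ if $W=0$. We obtain
\[
W_2(f(t),g(t))\le C'(W^{1/2}+W),\qquad t\le\min(T_*,T).
\]
This estimate can be restarted at the times $T_*,2T_*,\dots$, so finitely many steps cover $[0,T]$. For $f_0=g_0$ we get uniqueness.

The unique solution is the one of Appendix \ref{app:ex}, hence it satisfies \eqref{eq:bounds}. Statement (i) follows with $\gamma=2^{-\lceil T/T_*\rceil}$. Under the assumption of (ii), $L_\eps(t)\le Ce^{Ct}$ uniformly in $\eps$, and we let $\eps\to0$ in \eqref{eq:final}. \qed

\section{Comments and perspectives}\label{sec:comments}

For the logarithmic kernel there is no room in the estimates. Each dyadic range of relative velocities contributes a constant in Proposition \ref{prop:key}, which accounts for one logarithm. A pointwise bound on the deflection term in Lemma \ref{lem:cross} would add a second one, and Step 4 would then fail. It is avoided because $xG_0(x)$ is constant, so that the first term of \eqref{eq:Theta} varies on a single scale. We do not know the optimal exponent $\gamma$ in this case.

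Our results say nothing about $\alpha>1$. The scaling that preserves $\|f\|_\infty$ is $f(c^{\alpha-1}t,cx,c^{2-\alpha}v)$, so small scales then evolve arbitrarily fast and bounded data are supercritical. We make no claim in higher dimensions either. The proof relies on the fact that on the line, two particles that overtake each other must meet.

\appendix

\section{Existence of weak solutions}\label{app:ex}

Let $f_0\in\PM$, $f^\eps(t):=S^\eps_tf_0$, $\rho^\eps:=\rho_{f^\eps}$ and $E^\eps:=K_\eps*\rho^\eps$. By \eqref{eq:rhoE},
\[
\frac{\mathrm d}{\mathrm dt}M_2f^\eps=2\iint vE^\eps f^\eps\lesssim1+M_2f^\eps .
\]
Hence $f^\eps$ satisfies \eqref{eq:bounds}. The speed $\|(v,E^\eps)\|_{L^2(f^\eps)}$ is then bounded on bounded time intervals, uniformly in $\eps$. So the curves $f^\eps$ are equi-Lipschitz for $W_2$ on such intervals and have bounded second moments. Along a sequence $\eps\to0$, they converge narrowly at each time, and weakly-$*$ in $L^\infty$, to some $f$ satisfying \eqref{eq:bounds}.

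Let $E=K*\rho_f$. For $\eps\le\delta\le1$,
\[
E^\eps-E=(K_\eps-K_\delta)*\rho^\eps+K_\delta*(\rho^\eps-\rho_f)+(K_\delta-K)*\rho_f .
\]
By Lemma \ref{lem:cons}, the first term is $O(\delta^{1/12})$ in $L^2(0,T;L^3+L^\infty)$. The limit $\rho_f$ inherits the bound in $L^2(0,T;H^{1/4})$, so the same proof handles the third term. For fixed $\delta$, the second term is bounded and tends to zero pointwise. Thus $E^\eps\to E$ in $L^2_{\rm loc}$, and we can pass to the limit in the weak formulation.

\section{Propagation of smoothness}\label{app:reg}

We prove Theorem \ref{thm:reg}. Fix an integer $m\ge4$ and write $f=S^\eps_tf_0$, $\rho=\rho_f$, $E=K_\eps*\rho$. The function $f$ is smooth, with compact support at each time. For $T\le1$ set
\[
\Lambda:=3+\sup_{[0,T]}\|f\|_{H^m},\qquad P(t):=1+\max\{|x|+|v|:(x,v)\in\operatorname{supp}f(s),\ 0\le s\le t\},
\]
and $P:=P(T)$. The letter $\Gamma$ stands for any quantity of the form
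\[
C_0\,\Lambda^{CT}(\log\Lambda)^C .
\]
Here $C$ depends only on $m,\mu,M$, whereas $C_0$ may also depend on $T$, $\|f_0\|_{H^m}$ and $P(0)$. Neither depends on $\eps$.

\medskip
\textbf{Support.} Since $G_\ell$ is odd and $|G_\ell(x)|\le1/|x|$, splitting the convolution at $|x|=1/\Lambda$ and $|x|=1$ gives
\begin{equation}\label{eq:log}
\|K^\flat_\eps*u\|_\infty\lesssim\Lambda^{-1}\|u'\|_\infty+\|u\|_\infty\log\Lambda+\|u\|_1 .
\end{equation}
We have $\|f\|_{C^2}\le C\Lambda$. Taking $u=\rho(t)$ yields $\|E(t)\|_\infty\le CP(t)\log\Lambda$. By Gronwall's lemma $P\le P(0)\Lambda^{CT}$, and so $P+\|E\|_\infty\le\Gamma$.

\medskip
\textbf{First derivatives.} By \eqref{eq:G}, for $\delta>0$,
\[
\|\partial_x(K_\eps-K_{\eps+\delta})*\rho\|_\infty\le C\delta(1+\|\rho\|_{H^3})\le C_1\delta P\Lambda,
\]
with $C_1\ge1$. Take $\delta=1/(C_1P\Lambda)$. Proposition \ref{prop:flow} then applies with $\eps+\delta$ in place of $\eps$. By \eqref{eq:N},
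\[
L:=\sup_{s,t\in[0,T]}\|\nabla\Phi_{t,s}\|_\infty\le C|\log\delta|^{10}\delta^{-CT}\le\Gamma .
\]
Hence $\|\nabla f\|_\infty\le\Gamma$. Using \eqref{eq:log} with $u=\partial_x\rho$, we also get $\|\partial_xE\|_\infty\le\Gamma$.

\medskip
\textbf{Gain on the density.} Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and put $\widetilde E(t,x,v):=E(t,x)\chi(x/P)\chi(v/P)$. This function coincides with $E$ near the support of $f$, and
\[
\|\widetilde E\|_{W^{1,\infty}}\le\Gamma,\qquad\|\widetilde E(t)\|_{H^m}\le\Gamma\,(1+\|\rho(t)\|_{H^m})\le\Gamma\Lambda .
\]
The function $g=\partial_x^mf$ solves $\partial_tg+v\,\partial_xg=-\partial_v\partial_x^m(\widetilde Ef)$. The tame product estimate in $H^m$ gives $\|\partial_x^m(\widetilde Ef)\|_2\le\Gamma\Lambda$. So Lemma \ref{lem:av} yields $\|\rho\|_{L^2(0,T;H^{m+1/4})}\le\Gamma\Lambda$. Interpolating with $\|\rho(t)\|_2\le\Gamma$,
\begin{equation}\label{eq:gain}
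\|\rho\|_{L^2(0,T;H^m)}\le\Gamma\Lambda^{1-\frac1{4m+1}} .
\end{equation}

\medskip
\textbf{Higher derivatives.} Differentiate the Vlasov equation $m$ times. The terms containing at most one derivative of the vector field $(v,E)$ transport $\nabla^mf$ as a covariant tensor. The propagator of this transport has norm at most $L^m$. Since the flow preserves Lebesgue measure,
\[
\|\nabla^mf(t)\|_2\le CL^m\Big(\|\nabla^mf_0\|_2+\sum_{i=2}^m\int_0^T\big\||\nabla^i\widetilde E|\,|\nabla^{m-i+1}f|\big\|_2\dd s\Big).
\]
We use H\"older's inequality and the Gagliardo--Nirenberg inequality
\[
\|\nabla^lu\|_{2(m-1)/l}\le C\|u\|_\infty^{1-\frac l{m-1}}\|\nabla^{m-1}u\|_2^{\frac l{m-1}},\qquad0\le l\le m-1,
\]
for $u=\nabla\widetilde E$ and $u=\nabla f$. They bound the integrand of index $i$ by
\[
\Gamma\,\Lambda^{\frac{m-i}{m-1}}\big(1+\|\rho(s)\|_{H^m}\big)^{\frac{i-1}{m-1}} .
\]
As $i\ge2$, estimate \eqref{eq:gain} now gives
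\[
\Lambda\le C_0\,\Lambda^{1-\kappa+CT}(\log\Lambda)^C,\qquad\kappa:=\frac1{(m-1)(4m+1)} .
\]

Fix $T\le1$ with $CT\le\kappa/2$. Then $\Lambda$, and with it $P$, is bounded independently of $\eps$. This choice of $T$ depends only on $m,\mu,M$, so the argument can be repeated on $[T,2T]$, $[2T,3T]$, and so on. The limit constructed in Appendix \ref{app:ex} therefore belongs to $L^\infty_{\rm loc}(\R_+;H^m)$ for every $m$, and its support is bounded on bounded time intervals. Smoothness in time follows from the equation. \qed

\end{document}
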